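\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pot}{\mathbf P}
\newcommand{\BB}{\mathfrak B}
\newcommand{\MM}{\mathcal M}
\newcommand{\Div}{\operatorname{div}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\essliminf}{ess\,lim\,inf}
\DeclareMathOperator*{\esslimsup}{ess\,lim\,sup}

\begin{document}

\title[A two-sided potential estimate]{A two-sided potential estimate for the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the slow diffusion case, a supercaloric function of Barenblatt class lies at every point between two nonlinear heat potentials of constant multiples of its Riesz measure. The estimate has no error term, holds across the free boundary and allows measurable coefficients. We also give a necessary and sufficient condition for summability, and show that the Riesz measure near a point does not decide whether the function is infinite there.
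\end{abstract}

\maketitle

\section{Introduction}

We study non-negative solutions of the porous medium equation with a source,
\begin{equation}\label{pme}
u_t-\Div(A\nabla u^m)=\mu,\qquad m>1 .
\end{equation}
Here $\mu$ is a non-negative Radon measure and $A=A(x,t)$ is a measurable $n\times n$ matrix with $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|A\xi|\le\Lambda|\xi|$. For the general theory we refer to \cite{DGV} and \cite{V}. The results below are new already for $A=I$.

For $A=I$, Kinnunen, Lehtel\"a, Lindqvist and Parviainen \cite{KLLP} divide the positive $m$-supercaloric functions into two classes.
\begin{itemize}
\item {\bf Class $\BB$.} The pressure is locally integrable. The model is the Barenblatt solution, and every member solves \eqref{pme} with a measure $\mu$, its Riesz measure.
\item {\bf Class $\mathfrak M$.} The function blows up on a whole time slice, like the friendly giant, and has no Riesz measure.
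\end{itemize}
This raises the basic question about class $\BB$: how does $\mu$ determine the value of $u$ at a point?

For the heat equation the answer is Duhamel's formula, and for linear equations with measurable coefficients it is Aronson's Gaussian estimate \cite{A}. For the $p$-Laplace equation it is the two-sided estimate of Kilpel\"ainen and Mal\'y \cite{KM}. For the porous medium equation, Liskevich and Skrypnik \cite{LS} and B\"ogelein, Duzaar and Gianazza \cite{BDG} proved upper bounds in terms of a parabolic Riesz potential. That potential cannot be a lower bound, since it is positive ahead of the free boundary of the Barenblatt solution. To our knowledge no matching pair of bounds has been available.

The difficulty is that the diffusivity $u^{m-1}$ is itself unknown, and we build this into the potential. Fix $z_0=(x_0,t_0)$ and $T>0$. Put
\[
a=1+\tfrac n2(m-1),\qquad \tau_j=2^{-j}T,\qquad I_j=[t_0-\tau_j,\,t_0-\tau_{j+1}).
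\]
For a non-negative measure $\sigma$ and $\lambda>0$ let
\[
k_j(\lambda)=\iint_{\R^n\times I_j}\frac1{(4\pi(t_0-t))^{n/2}}
\exp\Big(-\frac{|x-x_0|^2}{4\lambda^{m-1}(t_0-t)}\Big)\,d\sigma(x,t).
\]
With $\lambda_0=0$ and $\sup\emptyset=0$, define the \emph{levels} and the \emph{potential} of $\sigma$ by
\begin{equation}\label{pot}
\lambda_{j+1}=\sup\{\lambda>0:\lambda^a\le\lambda_j^a+k_j(\lambda)\},\qquad
\Pot_T[\sigma](z_0)=\lim_{j\to\infty}\lambda_j .
\end{equation}
Thus the mass of each time block is transported by the heat kernel whose diffusivity corresponds to the level reached in that block. For $m=1$ this is Duhamel's formula. For a Dirac mass, the height and the radius of the support are comparable to those of the Barenblatt solution.

The class $\BB_A$ in our main result is given in Definition \ref{def}. For $A=I$ it contains class $\BB$, but its members need not be positive.

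\begin{theorem}\label{main}
There are $\eps_*>0$ and $C_*\ge1$, depending only on $n$, $m$ and $\Lambda$, with the following property. Let $u$ belong to $\BB_A$ in an open set containing $B(x_0,3R)\times(-\infty,t_0]$. Assume that $u=0$ for $t\le t_0-T$ and
\begin{equation}\label{small}
\esssup_{t<t_0}\int_{B(x_0,3R)}u(x,t)\,dx\le\eps_*R^n\Big(\frac{R^2}T\Big)^{\frac1{m-1}} .
\end{equation}
Let $\sigma$ be the restriction of the Riesz measure of $u$ to $B(x_0,R)\times[t_0-T,t_0)$. Then
\[
\Pot_T[\sigma/C_*](z_0)\le u(z_0)\le\Pot_T[C_*\sigma](z_0).
\]
\end{theorem}

The theorem applies at every point of every function in $\BB_A$. Indeed, we may replace $u$ by zero for $t\le t_0-T$, which turns its trace at that time into a part of the Riesz measure, and \eqref{small} holds when $T$ is small. The values $0$ and $\infty$ are allowed. The constant has to stand inside the potential, because multiplying the measure moves the free boundary.

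The upper bound is proved in Section \ref{sec:up} and the lower bound in Section \ref{sec:low}. We then obtain the following results.
\begin{itemize}
\item {\bf Comparison.} In the whole space, $u\le u'$ as soon as $\mu'\ge C\mu$, even when $u$ and $u'$ have different coefficients. See Corollary \ref{global}.
\item {\bf Summability.} For $q>m+\frac2n$, the $L^q$-norm of $u$ is comparable to that of an intrinsic maximal function of $\mu$. This takes over where the summability result of \cite{KLLP} stops. See Theorem \ref{sum}.
\item {\bf Infinity sets.} Two positive $m$-supercaloric functions can have the same Riesz measure near a point while only one of them is finite there. Hence no estimate of the elliptic form, with a potential of the local measure and an additive error, can be two-sided. See Theorem \ref{inf}.
\end{itemize}

Several ideas in the proof have earlier sources. Raising levels for the upper bound, and adding increments of infima for the lower bound, go back to \cite{KM}. For parabolic versions see \cite{LS}, \cite{BDG}, \cite{LSS} and, in the non-degenerate case, \cite{N}. The critical mass $\Theta$ below is that of \cite{AC} and \cite{BCP}, and the expansion of positivity is taken from \cite{DGV}. Avelin and Parviainen \cite{AP} recently added up intrinsic increments of capacitary potentials in their Wiener criterion for the $p$-parabolic equation. There one can subtract constants from solutions and compare solutions. Our proof does neither, and it has to keep track of Gaussian tails in a geometry that changes with the level.

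\section{Preliminaries}

Unless stated otherwise, $c$, $C$ and $\gamma$ are positive constants depending only on $n$, $m$ and $\Lambda$. We write $B_\rho=B(0,\rho)$, $\omega_n=|B_1|$, and
\[
\nu=m-1,\qquad p=n+\tfrac2\nu,\qquad
\ell(\rho,\tau)=(\rho^2/\tau)^{1/\nu},\qquad \Theta(\rho,\tau)=\rho^n\ell(\rho,\tau).
\]
The heat kernel is $\Gamma(x,s)=(4\pi s)^{-n/2}e^{-|x|^2/4s}$.

\begin{definition}\label{def}
A function $u\ge0$ is a weak supersolution if $u^m$ and $\nabla u^m$ are locally square integrable and $u_t-\Div(A\nabla u^m)\ge0$ in distributions. A function $u$ with values in $[0,\infty]$ belongs to $\BB_A$ if
\begin{itemize}
\item[(i)] $\min\{u,k\}$ is a weak supersolution for every $k>0$,
\item[(ii)] $u^m$ and $\nabla u^m$ are locally integrable, and
\item[(iii)] $u(x_0,t_0)=\essliminf_{(x,t)\to(x_0,t_0),\,t<t_0}u(x,t)$ at every point.
\end{itemize}
Its Riesz measure is $\mu=u_t-\Div(A\nabla u^m)$.
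\end{definition}

Condition (iii) only selects a representative. For $A=I$, every $m$-supercaloric function satisfies (i) and (iii) by \cite{KL}, and those of class $\BB$ satisfy (ii) by \cite[Theorem 3.1]{KLLP}.

By scaling we mean replacing $u$ by $\lambda^{-1}u(y+\rho x,\,s+\rho^2\lambda^{-\nu}t)$. This preserves the structure of the equation and divides both $\mu$ and spatial integrals of $u$ by $\lambda\rho^n$. The quantities $\ell$, $\Theta$ and the levels \eqref{pot} transform accordingly.

\begin{lemma}[Chain rule]\label{chain}
Let $g:[0,\infty)\to[0,\infty)$ be Lipschitz and non-increasing, and let $G(s)=\int_0^sg(r^m)\,dr$. If $u$ is a locally bounded weak supersolution, or $u\in\BB_A$, then
\begin{equation}\label{ren}
\partial_tG(u)-\Div(g(u^m)A\nabla u^m)\ge-g'(u^m)A\nabla u^m\cdot\nabla u^m .
\end{equation}
\end{lemma}

\begin{proof}
In the bounded case, average the differential inequality over $(t-h,t)$ and test with $g(u^m)\varphi$, where $\varphi\ge0$. By concavity,
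\[
G(u(t))-G(u(t-h))\ge g(u(t)^m)\,(u(t)-u(t-h)).
\]
Let $h\to0$. For $u\in\BB_A$, apply this to $\min\{u,k\}$ and let $k\to\infty$.
\end{proof}

The choice $g=1$ shows that $\mu\ge0$. If $g\le1$, subtracting \eqref{ren} from \eqref{pme} gives
\begin{equation}\label{ren2}
\partial_t(u-G(u))-\Div((1-g(u^m))A\nabla u^m)-g'(u^m)A\nabla u^m\cdot\nabla u^m\le\mu .
\end{equation}

For a level $l\ge0$ we always write
\[
v=(u-l)_+,\qquad w=(u^m-l^m)_+ .
\]
By (i) we have $v_t-\Div(A\nabla w)\le\mu$, with equality in open sets where $u\ge l$. For a ball $B$ and an interval $J=[t_1,t_2)$ define
\begin{align*}
M_l(B,t)&=\esslimsup_{s\uparrow t}\int_Bv(x,s)\,dx, & S_l(B,J)&=\sup_{t_1\le t\le t_2}M_l(B,t),\\
D_l(B,J)&=M_l(B,t_1)+\mu(B\times J), & N_l(B,J)&=S_l(B,J)+\mu(B\times J).
\end{align*}
Let $B\subset B'$ be concentric balls whose radii differ by $\delta$. Testing with a cut-off function gives
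\begin{equation}\label{K1}
M_l(B,t_2)\le M_l(B',t_1)+\mu(B'\times J)+\frac C\delta\iint_{B'\times J}|\nabla w| .
\end{equation}
If $u\ge l$ a.e.\ in $B'\times(t_1-h,t_2)$ for some $h>0$, then also
\begin{equation}\label{K2}
M_l(B,t_1)+\mu(B\times J)\le M_l(B',t_2)+\frac C\delta\iint_{B'\times J}|\nabla w| .
\end{equation}
In both inequalities the term $M_l(B',t)$ may be replaced by $\int_{B'}v(x,t)\,dx$ for a.e.\ $t$.

Next we collect some properties of the potential, with $z_0=(0,0)$. The levels increase with $j$ and with $\sigma$. The function
\[
k_j(\lambda)=\lambda^{a-1}\iint_{\R^n\times I_j}\Gamma(x,\lambda^\nu|t|)\,d\sigma
\]
is non-decreasing, and we set $k_j(0)=0$. If $\sigma$ has finite mass $\|\sigma\|$, then $k_j$ is bounded and continuous on $(0,\infty)$. Hence
\begin{equation}\label{P1}
\lambda_{j+1}^a=\lambda_j^a+k_j(\lambda_{j+1}),\qquad k_j(\lambda)\le\lambda^a\quad\text{for }\lambda\ge\lambda_{j+1}.
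\end{equation}
In particular $\lambda_j^a\le\tau_j^{-n/2}\|\sigma\|$, which implies
\begin{equation}\label{P2}
\Theta\big((\lambda_j^\nu\tau_j)^{1/2},T\big)\le\|\sigma\| .
\end{equation}
For $\lambda=\ell(\rho,\tau_j)$ we have $\lambda^a=\tau_j^{-n/2}\Theta(\rho,\tau_j)$, and a decomposition into annuli gives
\begin{equation}\label{P3}
c\,\frac{\sigma(B_\rho\times I_j)}{\Theta(\rho,\tau_j)}\le\frac{k_j(\lambda)}{\lambda^a}\le
C\sup_{\rho'\ge\rho}\frac{\sigma(B_{\rho'}\times I_j)}{\Theta(\rho',\tau_j)} .
\end{equation}

Finally we need one fact from the linear theory.

\begin{lemma}[Weak Harnack]\label{lin}
Let $L\ge8$, and let $\psi\ge0$ be a bounded weak supersolution of a linear uniformly parabolic equation $\psi_t=\Div(\tilde A\nabla\psi)$ in $B_L\times(-2,0)$. Then, for $|y|\le L/2$,
\[
\iint_{B(y,2)\times(-1,-1/4)}\psi\le e^{CL^2}\essinf_{B_1\times(-1/8,0)}\psi ,
\]
where $C$ depends only on $n$ and the ellipticity bounds of $\tilde A$.
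\end{lemma}

\begin{proof}
By \cite{M} and \cite{T}, the mean of $\psi$ over $B(x,s)\times(t-s^2,t)$ is at most $C$ times its essential infimum in $B(x,2s)\times(t+s^2,t+2s^2)$, provided that $B(x,4s)\times(t-2s^2,t+2s^2)$ lies in the domain. Take $s$ comparable to a small multiple of $1/L$. A chain of at most $CL^2$ such cylinders along a segment leads from any point of the first set in the statement to any point of the second. The first set is covered by $CL^{n+2}$ cylinders of this size.
\end{proof}

\section{Propagation of mass}

In this section $u$ belongs to $\BB_A$ in an open set containing $B\times\overline J$ for the balls and intervals that occur. We begin with a local version of the estimate of Boccardo and Gallou\"et \cite{BG}.

\begin{lemma}[Flux]\label{flux}
There is $q_0>1$ such that, if $0\le l\le1$, $|J|\le1$ and $N=N_l(B_3,J)\le1$, then
\[
\|w\|_{L^{q_0}(B_2\times J)}+\|\nabla w\|_{L^{q_0}(B_2\times J)}\le CN .
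\]
If $u\ge l$ a.e.\ in $B_3\times J$, the same holds with $N=S_l(B_3,J)$.
\end{lemma}

\begin{proof}
We may assume that $N>0$. Let $W=w/N$ and $\theta=1/(2m(n+2))$, and choose $g$ so that $g(u^m)=(1+W)^{-\theta}$. Let $\zeta\in C_0^\infty(B_3)$ satisfy $0\le\zeta\le1$, $\zeta=1$ in $B_2$ and $|\nabla\zeta|\le C\zeta^{(1+\theta)/(1+3\theta)}$. A high power of a cut-off function will do.

In the first case, test \eqref{ren2} with $\zeta^2$ and use $0\le u-G(u)\le v$. In the second case, test \eqref{ren} and use $0\le G(u)-G(l)\le v$. Integrating over $J$, we obtain in both cases
\[
E:=\iint(1+W)^{-1-\theta}|\nabla W|^2\zeta^2\le C+C\iint|\nabla W|\,\zeta|\nabla\zeta|<\infty .
\]
By Young's inequality, $E\le C+C\iint(1+W)^{1+\theta}|\nabla\zeta|^2$.

Since $l\le1$ and $N\le1$, we have $(1+W)^{1/m}\le C(1+v/N)$. Thus $\int_{B_3}(1+W)^{1/m}\,dx\le C$ for a.e.\ $t\in J$. Let $\phi=\zeta(1+W)^{(1-\theta)/2}$. H\"older's inequality and the embedding $W_0^{1,2}(B_3)\subset L^{2(n+2)/n}(B_3)$ give
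\[
X:=\iint\zeta^2(1+W)^{1+3\theta}=\iint\phi^2(1+W)^{\frac2{m(n+2)}}\le C\iint|\nabla\phi|^2<\infty .
\]
Consequently
\[
X+E\le C+C\iint(1+W)^{1+\theta}|\nabla\zeta|^2\le C+CX^{\frac{1+\theta}{1+3\theta}},
\]
and so $X+E\le C$. With $q_0=(1+3\theta)/(1+2\theta)$, H\"older's inequality gives $\iint_{B_2\times J}|\nabla W|^{q_0}\le E^{q_0/2}X^{1-q_0/2}$.
\end{proof}

We write $\beta=1-1/q_0$. Suppose that $l\le1$, $|J|\le1$, $0<\delta\le1\le H$ and $N=N_l(B_{\rho+\delta},J)\le H$. We may apply the lemma, scaled with $\lambda=H(3/\delta)^n$, to balls of radius $\delta/3$ and intervals of length at most $(\delta/3)^2\lambda^{-\nu}$. Summing, we obtain
\begin{equation}\label{cover}
\|w\|_{L^{q_0}(B_\rho\times J)}+\|\nabla w\|_{L^{q_0}(B_\rho\times J)}\le C(1+\rho)^n(H/\delta)^\gamma N .
\end{equation}
Again $N_l$ may be replaced by $S_l$ if $u\ge l$.

\begin{lemma}\label{step}
For every $\eta\in(0,1]$ there is $\eps(\eta)\in(0,1]$ with the following property. Let $B$ have radius $\rho$, and let $J=[t_1,t_2)$ with $|J|\le\tau$.
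\begin{itemize}
\item[(i)] If $l\rho^n+N_l(3B,J)\le\eps(\eta)\Theta(\rho,\tau)$, then
\[
N_l(B,J)\le2D_l(2B,J)+\eta N_l(3B,J).
\]
\item[(ii)] If $S_0(3B,J)\le\eps(\eta)\Theta(\rho,\tau)$, then
\[
M_0(B,t_1)+\mu(B\times J)\le M_0(2B,t_2)+\eta S_0(3B,J).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Scale with $\rho$ and $\lambda=\eps(\eta)\ell(\rho,\tau)$. Then Lemma \ref{flux} applies and $|J|\le\eps(\eta)^\nu$. Hence $\iint_{B_2\times J}|\nabla w|\le C\eps(\eta)^{\nu\beta}N$. Now use \eqref{K1} and \eqref{K2}.
\end{proof}

\begin{lemma}\label{prop}
There are $\eps_0\in(0,\min\{1,\omega_n\}]$ and $C_1\ge1$ with the following property. Let $|J|\le\tau$, $0<r\le\rho_0$, $l\le\eps_0\ell(r,\tau)$ and $\eps\le\eps_0$. Assume that
\[
N_l(B_{\rho_0},J)\le\eps\Theta(\rho_0,\tau),\qquad D_l(B_\rho,J)\le\eps\Theta(\rho,\tau)\quad\text{for }r\le\rho\le\rho_0 .
\]
Then
\begin{align}
N_l(B_\rho,J)&\le C_1\eps\,\Theta(\rho,\tau)\quad\text{for }r\le\rho\le\rho_0,\label{far}\\
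N_l(B_r,J)&\le C_1D_l(B_{\rho_0},J)+C_1(r/\rho_0)^{p+n+1}N_l(B_{\rho_0},J).\label{decay}
\end{align}
\end{lemma}

\begin{proof}
Let $\eta=3^{-(p+n+1)}$, $\rho_i=3^{-i}\rho_0$ and $N_i=N_l(B_{\rho_i},J)$. Choose $\eps_0$ with $(1+4\cdot9^p)\eps_0\le\eps(\eta)$. If $N_i\le4\cdot3^p\eps\Theta(\rho_i,\tau)$ and $\rho_{i+1}\ge r$, then Lemma \ref{step} gives
\[
N_{i+1}\le2D_l(B_{\rho_i},J)+\eta N_i\le4\eps\Theta(\rho_i,\tau)=4\cdot3^p\eps\Theta(\rho_{i+1},\tau).
\]
Induction proves \eqref{far}. The first inequality also gives $N_i\le4D_l(B_{\rho_0},J)+\eta^iN_0$, and \eqref{decay} follows.
\end{proof}

Fix $\eps_1>0$ so that $2^{p+1}C_1\eps_1\le\eps_0$ and $2(\omega_n+1)\eps_1\le\eps_0$. The next lemma shows that a Gaussian bound for the excess over a level is propagated, although the diffusivity is unbounded.

\begin{lemma}[Gaussian tails]\label{gauss}
There are $\kappa,d_0\in(0,1)$ with the following property. Let $J=[-1,t_2)$ with $t_2<0$, and let $l\le\eps_1$ and $e^{-\kappa R^2}\le d\le d_0$. Assume that $N_l(B_R,J)\le2\eps_1R^p$ and
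\[
D_l(B_\rho,J)\le\min\{de^{\kappa\rho^2},\,2\eps_1\rho^p\}\quad\text{for }1\le\rho\le R .
\]
Then
\[
N_l(B_\rho,J)\le\min\{Cde^{34\kappa\rho^2},\,2C_1\eps_1\rho^p\}\quad\text{for }1\le\rho\le R .
\]
\end{lemma}

\begin{proof}
The polynomial bound is \eqref{far}. Define $L$ by $de^{2\kappa L^2}=1$. Then $L\le R$, and once $\kappa$ is fixed we can make $L$ as large as we please by decreasing $d_0$. If $\rho\ge L/2$, then $de^{8\kappa\rho^2}\ge1$, and the Gaussian bound follows from the polynomial one. It remains to consider $\rho\le L/2$.

Let $\langle y\rangle^2=1+\kappa|y|^2$ and $s(y)=\kappa^{-1/2}\langle y\rangle^{-1}$, and let $B^y=B(y,s(y))$. For $|y|\le L/2$ we apply \eqref{decay} with centre $y$, $\tau=1$, $r=3\kappa^{-1/2}$ and $\rho_0=L/2$. This is legitimate because $N_l(B_L,J)\le\eps_0(L/2)^p$ and $D_l(B_L,J)\le e^{-\kappa L^2}$. For large $L$ it gives
\begin{equation}\label{tiny}
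N_l(3B^y,J)\le C(\kappa)L^{-n-1}\le L^{-n}\le\min\{1,s(y)^n\}.
\end{equation}

Define
\[
\Psi(y,t)=d\,e^{(33+t)\langle y\rangle^2},\qquad
Z=\sup\Big\{\frac{M_l(B^y,t)}{\Psi(y,t)}:|y|\le\tfrac L2,\ t\in\overline J\Big\}.
\]
By \eqref{tiny}, $Z$ is finite and the quotient is at most one when $|y|\ge L/4$.

Let $|y|\le L/4$. If $y'\in3B^y$, then $\langle y'\rangle^2\le\langle y\rangle^2+15$ and $s(y')\ge s(y)/4$, and $|y'|\le L/2$ for large $L$. Covering $3B^y$ by boundedly many balls $B^{y'}$, we find $C_2=C_2(n)\ge1$ such that
\[
M_l(3B^y,t)\le C_2Z\,\Psi(y,t),\qquad D_l(3B^y,J)\le e^{15}\Psi(y,t).
\]
Now choose $\eta=1/(4C_2)$, then $\theta=(\eps(\eta)/2)^\nu$, and then $\kappa$ so that $8C_2e^{-\theta/\kappa}\le1$.

For $t\in\overline J$ with $t>-1$, put $t'=\max\{-1,t-\theta s(y)^2\}$. Since $\eps(\eta)\Theta(s,\theta s^2)=2s^n$, \eqref{tiny} allows us to use Lemma \ref{step}(i) in $B^y\times[t',t)$. If $t'>-1$, then $\Psi(y,t')=e^{-\theta/\kappa}\Psi(y,t)$. If $t'=-1$, the initial term is at most $D_l(3B^y,J)$. In either case
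\[
M_l(B^y,t)\le\big(C+2C_2e^{-\theta/\kappa}Z+\eta C_2Z\big)\Psi(y,t)\le\big(C+\tfrac12Z\big)\Psi(y,t).
\]
For $t=-1$ the same bound is immediate. Hence $Z\le C$. Finally, $B_\rho$ is covered by $C\rho^{2n}$ balls $B^y$ with $|y|\le\rho$, so that $S_l(B_\rho,J)\le C\rho^{2n}de^{33\kappa\rho^2}$.
\end{proof}

\section{The upper estimate}\label{sec:up}

We first show that a slight increase of the level reduces the excess at a smaller scale. The constant $\kappa$ is that of Lemma \ref{gauss}.

\begin{lemma}\label{raise}
There are $b,K>1$, $\gamma_0\in(0,\frac12]$ and $d_1>0$, with $b^2$ a power of two, such that the following holds. Let $J=[-1,-b^{-2})$, $\eps_1/2\le l\le\eps_1$ and $e^{-\kappa R^2}\le d\le d_1$. Assume that $N_0(B_R,J)\le\eps_1R^p$ and that, for $1\le\rho\le R$,
\[
M_l(B_\rho,-1)\le\min\{\tfrac12de^{\kappa\rho^2},\eps_1\rho^p\},\qquad
\mu(B_\rho\times J)\le\min\{\gamma_0de^{\kappa\rho^2},\eps_1\rho^p\}.
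\]
Then
\[
M_{l+Kd}(B_{\rho/b},-b^{-2})\le b^{-n}\min\{\tfrac14de^{\kappa\rho^2},\eps_1\rho^p\}\quad\text{for }1\le\rho\le bR .
\]
\end{lemma}

\begin{proof}
Take $b^2\ge68$ and $b^{2/\nu}\ge2C_1$, and let $d_1\le\min\{d_0,\eps_1\}$. Lemma \ref{gauss} gives the claim for $\rho\ge\rho_1$, where $\rho_1\ge b$ is a sufficiently large constant. It remains to show that
\[
M_{l+Kd}(B_{\rho_1},-b^{-2})\le\tfrac14b^{-n}d .
\]
If $d_1$ is small, then $R\ge\rho_1+2$ and $N_l(B_{\rho_1+2},J)\le Cd\le1$. Since $l\ge\eps_1/2$, we have $v\le Cw$. By \eqref{cover}, the $L^{q_0}$-norms of $v$ and $\nabla w$ in $Q=B_{\rho_1+1}\times J$ are at most $Cd$. The set $E=Q\cap\{v>Kd\}$ has measure at most $C/K$.

We use \eqref{K1} at the level $l+Kd$ and average the initial time over $(-1,-\frac12)$. This gives
\[
M_{l+Kd}(B_{\rho_1},-b^{-2})\le C\iint_E(v+|\nabla w|)+\mu(Q)\le\big(CK^{-\beta}+\gamma_0e^{\kappa(\rho_1+1)^2}\big)d .
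\]
Choose $K$ large and $\gamma_0$ small.
\end{proof}

In the rest of this section and in Section \ref{sec:low} we assume the hypotheses of Theorem \ref{main}, with $z_0=(0,0)$. The functions $k_j$ refer to $\sigma$. The constant $\eps_*$ is chosen last. By \eqref{small} and Lemma \ref{step}(ii),
\begin{equation}\label{outer}
\|\sigma\|\le2\eps_*\Theta(R,T),\qquad N_0(B_R,J)\le3\eps_*\Theta(R,T)\quad\text{if }\overline J\subset[-T,0).
\end{equation}

Let $\lambda\ge0$. We say that $u$ is \emph{$(\eps,\lambda)$-small at $-\tau$} if
\[
M_0(B_\rho,-\tau)\le\eps\Theta(\rho,\tau)\quad\text{for all }\rho\in(0,R]\text{ with }\ell(\rho,\tau)\ge\lambda .
\]
We say that $\mu$ is \emph{$(\eps,\lambda)$-small on $[-\tau,-\tau')$} if $\mu(B_\rho\times[-\tau,-\tau'))$ satisfies the same bounds. Taking $\rho^2=\lambda^\nu\tau$ and using Definition \ref{def}(iii), we see that for $\lambda>0$
\begin{equation}\label{value}
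u(0,0)\le\lambda\quad\text{if $u$ is $(\eps_0/2,\lambda)$-small at a sequence of times tending to }0 .
\end{equation}

\begin{lemma}\label{stage}
There are $\eps_2\in(0,\eps_1]$ and $K_1\ge1$ with the following property. Let $\lambda>0$, $\tau\le T$, $\lambda^\nu\tau\le\eps_2R^2$ and $i\ge0$. Assume that $u$ is $(\eps_2,\lambda)$-small at $-\tau$, that $\mu$ is $(\eps_1,\lambda)$-small on $J_h=[-\tau b^{-2h},-\tau b^{-2h-2})$ for $0\le h<i$, and that
\begin{equation}\label{heat}
\iint_{B_R\times[-\tau,-\tau b^{-2i})}\Gamma(x,(K_1\lambda)^\nu|t|)\,d\mu\le\eps_2\lambda .
\end{equation}
Then $u$ is $(\eps_0/2,\lambda)$-small at $-\tau b^{-2i}$.
\end{lemma}

\begin{proof}
Scale so that $\lambda=\tau=1$, and let $K_1^\nu=b^2/\kappa$. Put $g_i=0$ and
\[
g_h=b^{hn}\iint_{B_R\times J_h}e^{-\kappa b^{2h}|x|^2}\,d\mu\quad\text{for }h<i .
\]
Then $\sum_hg_h\le C\eps_2$ by \eqref{heat}. Let $\delta_{-1}=4\eps_2\sup_\rho\rho^pe^{-\kappa\rho^2}$ and $l_0=\eps_1/2$, and define
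\[
\delta_h=\tfrac12\delta_{h-1}+g_h/\gamma_0+e^{-\kappa b^{2h}R^2},\qquad l_{h+1}=l_h+K\delta_h .
\]
Since $R^{-2}\le\eps_2$, we have $\sum_h\delta_h\le C\eps_2$. Thus, if $\eps_2$ is small, $\delta_h\le d_1$ and $l_h\le\eps_1$ for all $h\le i$. We claim that, for $0\le h\le i$,
\[
M_{l_h}(B_{\rho b^{-h}},-b^{-2h})\le b^{-hn}\min\{\tfrac12\delta_he^{\kappa\rho^2},\eps_1\rho^p\},\qquad1\le\rho\le b^hR .
\]
For $h=0$ this follows from the assumption on $u$. The step from $h$ to $h+1$ is Lemma \ref{raise} at the spatial scale $b^{-h}$, with $d=\delta_h$. Its assumptions on $\mu$ follow from $g_h\le\gamma_0\delta_h$ and the smallness of $\mu$, and its assumption on $N_0$ follows from \eqref{outer}. To finish, use $u\le\eps_1+(u-l_i)_+$ and $(\omega_n+1)\eps_1\le\eps_0/2$.
\end{proof}

Fix a power of two $b_1\ge b^2$ such that $K_2=b_1^{1/\nu}$ satisfies $C_1\eps_0\le K_2\eps_2$. Applying \eqref{far} with $l=0$ and $\rho_0=R$, we obtain a way to restore the constant $\eps_2$ at the cost of a higher level.

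\begin{lemma}\label{convert}
Let $\lambda\ge0$ and $\tau\le T$. If $u$ is $(\eps_0/2,\lambda)$-small at $-\tau$ and $\mu$ is $(\eps_1,\lambda)$-small on $[-\tau,-\tau/b_1)$, then $u$ is $(\eps_2,K_2\lambda)$-small at $-\tau/b_1$.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Let $\lambda_j$ be the levels of $C_*\sigma$. We may assume that $\lambda_\infty=\lim\lambda_j<\infty$. We first observe that, if $C_*$ is large,
\begin{equation}\label{musmall}
\mu\text{ is }\Big(\eps_1,\frac{\lambda_{j'}}{K_1K_2}\Big)\text{-small on }[-\tau_j,-\tau_{j'})\quad\text{whenever }1<\tau_j/\tau_{j'}\le b_1 .
\end{equation}
Indeed, let $\rho$ be one of the radii in question and let $\rho'=(K_1K_2)^{\nu/2}\rho$. For $j\le h<j'$ we have $\ell(\rho',\tau_h)\ge\lambda_{h+1}$. Thus \eqref{P1} and \eqref{P3} give $\sigma(B_{\rho'}\times I_h)\le CC_*^{-1}\Theta(\rho,\tau_j)$, and we sum over the boundedly many $h$.

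Call $j$ a \emph{starting index} if $u$ is $(\eps_2,\lambda_j/K_1)$-small at $-\tau_j$. Clearly $0$ is a starting index. Let $j$ be one.

If $\lambda_j=0$, define $j'$ by $\tau_{j'}=\tau_j/b_1$. By \eqref{musmall} and Lemma \ref{convert}, applied with the level $\lambda_{j'}/(K_1K_2)$, $j'$ is a starting index.

If $\lambda_j>0$, let $\lambda=\lambda_j/K_1$ and define $j_i$ by $\tau_{j_i}=b^{-2i}\tau_j$. Consider an $i$ with $\lambda_{j_i}\le K_2\lambda_j$. Then
\[
\sum_{j\le h<j_i}k_h(\lambda_j)\le\sum_{j\le h<j_i}k_h(\lambda_{h+1})\le C_*^{-1}K_2^a\lambda_j^a ,
\]
which implies \eqref{heat} with $\tau=\tau_j$ when $C_*$ is large. The smallness of $\mu$ on the intervals $J_h$ follows from \eqref{musmall}. Moreover, $\lambda^\nu\tau_j\le\eps_2R^2$ by \eqref{P2} and \eqref{outer}, when $\eps_*$ is small. By Lemma \ref{stage}, $u$ is $(\eps_0/2,\lambda)$-small at $-\tau_{j_i}$.

Either this applies to every $i$, or there is a last $i$ with $\lambda_{j_i}\le K_2\lambda_j$. In the latter case define $j'$ by $\tau_{j'}=\tau_{j_i}/b_1$. Then $j'\ge j_{i+1}$, so that $\lambda_{j'}/(K_1K_2)\ge\lambda$. By \eqref{musmall} and Lemma \ref{convert}, $j'$ is a starting index.

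In all cases $u$ is $(\eps_0/2,\lambda_\infty)$-small at $-\tau_j$ for infinitely many $j$. By \eqref{value}, $u(0,0)\le\lambda$ for every $\lambda>\lambda_\infty$.
\end{proof}

\section{The lower estimate}\label{sec:low}

The first lemma is the expansion of positivity from \cite{DGV}. We include the argument, since our supersolutions may jump in time.

\begin{lemma}\label{expand}
Let $u$ be a bounded weak supersolution in $B_3\times(-1,T')$. Assume that $|B_1\cap\{u(\cdot,s)\ge1\}|\ge\alpha>0$ for a set of times $s\in(-1,0)$ of positive measure. Then $u\ge c\,t^{-1/\nu}$ a.e.\ in $B_1\times(C,T')$, where $c$ and $C$ depend also on $\alpha$.
\end{lemma}

\begin{proof}
Let $z=(k^m-u^m)_+$ and $\Phi(r)=\int_r^\infty(k^m-s^m)_+\,ds$. Testing \eqref{ren}, with $g(s)=(k^m-s)_+$, gives for a.e.\ $t_1<t_2$
\begin{equation}\label{energy}
\Big[\int\Phi(u)\zeta^2\,dx\Big]_{t_1}^{t_2}+c\iint|\nabla z|^2\zeta^2\le C\iint\big(z^2|\nabla\zeta|^2+\Phi(u)\zeta|\zeta_t|\big).
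\end{equation}
Take $k\le1$ and a cut-off function $\zeta(x)$ between $B_{1-\delta}$ and $B_1$, and start at one of the given times. Since $\Phi(r)\ge(1-2\eta)\Phi(0)$ for $r<\eta k$, we obtain
\[
(1-2\eta)\,|B_{1-\delta}\cap\{u(\cdot,t)<\eta k\}|\le|B_1|-\alpha+C\delta^{-2}k^\nu(t+1).
\]
Choose $\delta$, $\eta$ and $k^\nu t$ small in terms of $\alpha$. It follows that $u(\cdot,t)\ge c_1t^{-1/\nu}$ on a subset of $B_1$ of measure $\alpha/2$, for a.e.\ $t\in(1,T')$.

The function $V(x,s)=e^{s/\nu}u(x,e^s)$ is a weak supersolution for the matrix $A(x,e^s)$. For a.e.\ $s\in(0,\log T')$ it is at least $c_1$ on a subset of $B_1$ of measure $\alpha/2$. Let $k$ be small and let $J\subset(0,\log T')$ be an interval of length $k^{-\nu}$. For $g(s)=(s+k^m)^{-1}$ we have $0\le G\le Ck^{-\nu}$, and so \eqref{ren} gives
\[
\iint_{B_2\times J}|\nabla\log(V^m+k^m)|^2\le C|J| .
\]
Poincar\'e's inequality for $\log_+(c_1^m/(V^m+k^m))$ now yields
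\[
|(B_2\times J)\cap\{V<k\}|\le C|J|\big(\log(c_1^m/2k^m)\big)^{-2}.
\]

Scale so that $k=|J|=1$, and use \eqref{energy} for $V$ at the levels $(1+2^{-i})/2$ in shrinking cylinders. At these levels $z^2\le C\Phi(V)$. By the parabolic Sobolev inequality, the measures $Y_i$ of the sublevel sets satisfy $Y_{i+1}\le C^{i+1}Y_i^{1+2/(n+2)}$. If the original $k$ is a sufficiently small constant, then $Y_i\to0$. Thus $V\ge k/2$ in $B_1$ during the second half of $J$. Since $J$ was arbitrary, the claim follows.
\end{proof}

The next lemma is an Aronson--Caffarelli estimate that includes the Riesz measure.

\begin{lemma}\label{AC}
There is $C_3\ge1$ such that, if $\rho\le R$, $\tau\le T$ and
\[
N_0(B_\rho,[-\tau,-\tau/2))>C_3\Theta(\rho,\tau),
\]
then $u\ge\ell(\rho,\tau)$ a.e.\ in $B_\rho\times(-\tau/4,0)$.
\end{lemma}

\begin{proof}
We shall choose $K_3\ge3$ and then $H\ge K_3^p$. By \eqref{cover} and \eqref{K2} with $l=0$, a bound for $S_0$ in $B_{3\rho}$ implies a bound for $N_0$ in $B_\rho$. Hence, if $C_3$ is large in terms of $H$, there is $s_0\in[-\tau,-\tau/2]$ with $M_0(B_{3\rho},s_0)\ge H\Theta(\rho,\tau)$.

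Let $K_4=2^{1/\nu}3^p$ and $\eta=1/(2K_4)$, and put
\[
\rho_i=3^iK_3\rho,\qquad H_i=K_4^iH\Theta(\rho,\tau).
\]
Define $h_i$ by $H_{i+1}=\eps(\eta)\Theta(\rho_i,h_i)$. Then $h_i=2^{-i}h_0$, and $h_0/\tau\to0$ as $H\to\infty$. Given $s_i$ with $M_0(B_{\rho_i},s_i)\ge H_i$, choose, if possible, $s_{i+1}\in[s_i,s_i+h_i]$ with $M_0(B_{\rho_{i+1}},s_{i+1})\ge H_{i+1}$. At every stage \eqref{small} gives
\[
\Theta(\rho_i,\tau)\le H_i\le\eps_*\Theta(R,T).
\]
Thus $\rho_i\le R/2$, and the process stops at some $i$.

For $J=[s_i,s_i+h_i)$ we now have $S_0(B_{3\rho_i},J)\le K_4H_i$. By Lemma \ref{step}(ii), $\int_{B_{2\rho_i}}u\,dx\ge H_i/2$ for a.e.\ $t\in J$. By Lemma \ref{flux}, the mean of $u^{mq_0}$ over $B_{2\rho_i}\times J$ is at most $C(H_i\rho_i^{-n})^{mq_0}$. Therefore $u\ge cH_i\rho_i^{-n}$ on a fixed fraction of this cylinder.

Apply Lemma \ref{expand} to a truncation of $u$, scaled to this level and to the radius $2\rho_i$. With $s=s_i+h_i$ we obtain
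\[
u(x,t)\ge c\,\ell(\rho_i,t-s)\quad\text{a.e.\ in }B_{2\rho_i}\times(s+Ch_i,0),
\]
where $c$ and $C$ do not depend on $K_3$ or $H$. Here $-\tau\le s\le-\tau/2+2h_0$. Choose $K_3$ with $cK_3^{2/\nu}\ge1$, and then $H$ with $(2+C)h_0\le\tau/4$.
\end{proof}

Small amounts of mass above a positive background are handled by a linear estimate.

\begin{lemma}\label{reverse}
Let $\frac13\le l\le1\le H$. Assume that $u\ge l$ a.e.\ in $B_2\times(-2,0)$ and that $S_l(B_2,[-1,-\frac14))\le H$. Then
\[
\mu(B_1\times[-1,-\tfrac12))\le CH^\gamma d,\qquad\text{where}\quad d=\iint_{B_2\times(-1,-1/4)}\min\{u-l,1\}.
\]
\end{lemma}

\begin{proof}
For $0\le s\le1$ let $J_s=[-1,-\frac12+\frac s4)$, $Q_s=B_{1+s}\times J_s$ and $\phi(s)=S_l(B_{1+s},J_s)\le H$. Let $s<s'$ and $\delta=s'-s$, and put $Q=Q_{(s+s')/2}$. By \eqref{cover} and $v\le Cw$, the $L^{q_0}$-norms of $v$ and $\nabla w$ in $Q$ are at most $X\phi(s')$, where $X=C(H/\delta)^\gamma\ge1$. Since $|Q\cap\{v>1\}|\le d$, we have $\iint_Qv\le d+d^\beta X\phi(s')$.

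In \eqref{K2}, average the final time over $(t_1,t_1+h)$, where $h\le\delta/8$. This gives
\[
\phi(s)\le h^{-1}d+\big(h^{-1}Xd^\beta+C\delta^{-1}h^\beta X\big)\phi(s').
\]
Choose $h=c(\delta/X)^{1/\beta}$, so that $C\delta^{-1}h^\beta X\le\frac14$. By Young's inequality, $h^{-1}Xd^\beta\le\frac14+C(X/h)^{1/\beta}d$. Using $\phi(s')\le H$ in the last term, we arrive at
\[
\phi(s)\le\tfrac12\phi(s')+C(H/\delta)^{\gamma}d
\]
with a larger $\gamma$. The usual iteration lemma \cite[Lemma 6.1]{G} gives $\phi(\frac12)\le CH^\gamma d$. One more application of \eqref{K2} and \eqref{cover} bounds $\mu(Q_0)$ by $CH^\gamma\phi(\frac12)$.
\end{proof}

We now introduce the levels actually attained by $u$:
\[
U_j=\sup\{\lambda\ge0:\ \rho=(\lambda^\nu\tau_j)^{1/2}\le R\ \text{ and }\ u\ge\lambda\text{ a.e.\ in }B_\rho\times(-\tau_j,0)\}.
\]
They are finite and non-decreasing in $j$, and $U_j\le u(0,0)$. By Lemma \ref{AC},
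\begin{equation}\label{nojump}
N_0(B_\rho,I_j)\le C_3\Theta(\rho,\tau_j)\quad\text{if }\rho\le R\text{ and }\ell(\rho,\tau_j)>U_{j+2}.
\end{equation}
Together with \eqref{P3}, and with \eqref{outer} for $\rho>R$, this gives
\begin{equation}\label{single}
k_j(\lambda)\le C\max\{\lambda,U_{j+2}\}^a\quad\text{for all }\lambda>0 .
\end{equation}

\begin{lemma}\label{total}
There is $\delta\in(0,1)$ such that $\sum_{i\le j}k_i(\delta U_{i+2})\le CU_{j+2}^a$ for every $j$.
\end{lemma}

\begin{proof}
For $\lambda>0$ let $\mathcal I=\{j:\lambda/3<U_{j+2}\le2\lambda/3\}$. It suffices to prove that
\[
\sum_{j\in\mathcal I}k_j(\delta\lambda)\le C\lambda^a ,
\]
for then we can sum over $\lambda=\frac32\,2^{-h}U_{j+2}$, $h\ge0$. Scale so that $\lambda=1$.

The set $\mathcal I$ is an interval of integers. Let $j_0$ be its first element, and let $j_1=j_0+h_0$, where $h_0$ is the least integer with $2^{h_0-2}\ge3^\nu$. Put
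\[
r_j=\tau_j^{1/2},\qquad Q_j=B_{r_j}\times(-\tau_j,0),\qquad e_j=\essinf_{Q_j}u .
\]
Since $U_{j_0+2}>\frac13$, we have $r_{j_1}\le R$ and $e_{j_1}\ge\frac13$. The numbers $e_j$ increase for $j\ge j_1$. Call $j$ \emph{good} if $j\ge j_1+6$ and $j+1\in\mathcal I$. For such $j$ we have $U_{j+3}<1$, and hence $e_{j+3}<1$. At most $h_0+7$ elements of $\mathcal I$ are not good, and \eqref{single} takes care of them.

Let $j$ be good and let $6\le h\le j-j_1$. Put $l=e_{j-h}$ and $L=2^{h/2}$, and rescale for a moment so that $r_j=1$. Then $u\ge l$ in $B_L\times(-2,0)$. By \eqref{nojump} for $j$ and $j+1$, we have $S_l(B_L,[-1,-\frac14))\le CL^p$. The function $\min\{u-l,1\}$ is a weak supersolution of the linear equation with the matrix $m\min\{u,l+1\}^\nu A$, whose ellipticity bounds depend only on $m$ and $\Lambda$. Lemmas \ref{reverse} and \ref{lin} give
\[
\mu(B(y,1)\times I_j)\le e^{CL^2}(e_{j+3}-e_{j-h})\quad\text{for }|y|\le L/2 .
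\]
Covering $B_{L/2}$ and scaling back, we obtain
\begin{equation}\label{incr}
\mu(B_{r_{j-h}/2}\times I_j)\le e^{C2^h}r_j^n\,(e_{j+3}-e_{j-h}).
\end{equation}

Now split the integral that defines $k_j(\delta)$ by the spheres $|x|=r_{j-h}/2$, $6\le h\le j-j_1$. In the innermost ball use \eqref{incr} with $h=6$. In the annulus with outer radius $r_{j-h}/2$, the exponential factor is at most $\exp(-2^{h-5}\delta^{-\nu})$. For small $\delta$ this dominates the factor $e^{C2^h}$ in \eqref{incr}. Outside the largest sphere, the kernel is at most $\exp(-c2^{j-j_1})$ times the kernel of $k_j(1)$, and $k_j(1)\le C$ by \eqref{single}. Therefore
\[
k_j(\delta)\le C\sum_{h=6}^{j-j_1}e^{-2^h}(e_{j+3}-e_{j-h})+C\exp(-c2^{j-j_1}).
\]
For fixed $h$, the sum of $e_{j+3}-e_{j-h}$ over the good $j\ge j_1+h$ telescopes and is at most $h+3$. Summing over $h$ completes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
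Let $\lambda_j$ be the levels of $\sigma/C_*$. We show by induction that $\lambda_j\le\delta U_{j+1}$. This is clear for $j=0$. If it holds up to $j$, then \eqref{P1} and Lemma \ref{total} give
\[
C_*\lambda_j^a=\sum_{i<j}k_i(\lambda_{i+1})\le CU_{j+1}^a .
\]
Let $\lambda>\delta U_{j+2}$. By \eqref{single},
\[
C_*\lambda_j^a+k_j(\lambda)\le C\delta^{-a}\lambda^a<C_*\lambda^a
\]
when $C_*$ is large. Thus $\lambda_{j+1}\le\delta U_{j+2}$. Since $U_j\le u(0,0)$, the proof is complete.
\end{proof}

\begin{remark}
(1) The theorem covers equations $u_t-\Div\mathbf A(x,t,u,\nabla u^m)=\mu$ with $\mathbf A(x,t,u,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|\mathbf A(x,t,u,\xi)|\le\Lambda|\xi|$. Given $u$, put $\xi=\nabla u^m$ and
\[
A=|\xi|^{-2}\mathbf A\otimes\xi+\Lambda^3(I-|\xi|^{-2}\xi\otimes\xi),
\]
with $A=I$ where $\xi=0$. This matrix is uniformly elliptic and $A\xi=\mathbf A$.

(2) By \eqref{P1}, $\lambda_{j+1}-\lambda_j\le\lambda_{j+1}^{1-a}k_j(\lambda_{j+1})$ when $\lambda_{j+1}>0$. Hence, for every $\lambda>0$,
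\[
\Pot_T[\sigma](0,0)\le\lambda+C\iint_{\R^n\times[-T,0)}(|x|^2+\lambda^\nu|t|)^{-n/2}\,d\sigma .
\]
This is the Riesz potential that appears in the upper bounds of \cite{LS} and \cite{BDG}.
\end{remark}

\section{Comparison and summability}

In this section and the next we consider functions in the whole space.

\begin{corollary}\label{global}
Let $u\in\BB_A$ in $\R^{n+1}$, with $u=0$ for $t\le0$. Assume that $\esssup_{t<T}\int_{B_R}u\,dx=o(R^p)$ as $R\to\infty$, for every $T$. Then, with $C=2C_*$,
\[
\Pot_t[\mu/C](x,t)\le u(x,t)\le\Pot_t[C\mu](x,t)\quad\text{for all }x\in\R^n,\ t>0 .
\]
If $u'\in\BB_{A'}$ is another such function, with the same $\Lambda$ and with $\mu'\ge C^2\mu$, then $u\le u'$ everywhere.
\end{corollary}

\begin{proof}
Theorem \ref{main} applies for all large $R$, and the upper bound follows by monotonicity. For the lower bound it suffices to show, for any measure $\sigma$, that each level $\lambda_j$ of $\sigma/2$ is at most the limit of the corresponding levels of the restrictions of $\sigma$ to $B(x,R)\times\R$. Suppose that this holds for $j$, and that $\lambda>\lambda_j$ satisfies $\lambda^a\le\lambda_j^a+\frac12k_j(\lambda)$. Then $\lambda^a<\lambda_j^a+k_j(\lambda)$. By monotone convergence, $\lambda$ is admissible in \eqref{pot} for the restriction when $R$ is large. This proves the claim for $j+1$.
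\end{proof}

For $z=(x,t)$ define
\begin{align*}
Q_r^\lambda(z)&=B(x,r)\times(t-\lambda^{-\nu}r^2,\,t+\lambda^{-\nu}r^2),\\
\MM\mu(z)&=\sup\{\lambda>0:\mu(Q_r^\lambda(z))>\lambda r^n\text{ for some }r>0\}.
\end{align*}
The following theorem is a counterpart of the inequality of Muckenhoupt and Wheeden \cite{MW}, and we use their good-$\lambda$ method.

\begin{theorem}\label{sum}
Let $u\in\BB_A$ in $\R^{n+1}$, with $u=0$ for $t\le0$ and $\esssup_t\int_{\R^n}u\,dx<\infty$. Then, for every $q>m+\frac2n$,
\[
C^{-1}\|\MM\mu\|_{L^q(\R^{n+1})}\le\|u\|_{L^q(\R^{n+1})}\le C\|\MM\mu\|_{L^q(\R^{n+1})},
\]
where $C$ depends only on $n$, $m$, $\Lambda$ and $q$.
\end{theorem}

\begin{proof}
Condition \eqref{small} holds about every point for all large $R$. Thus we may use Lemmas \ref{stage} and \ref{AC} with $R=\infty$, and $\mu$ is finite by \eqref{outer}. For fixed $\lambda$ the cylinders $Q_r^\lambda$ are balls of a doubling metric, so that Vitali's covering lemma applies with constants independent of $\lambda$.

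If $\MM\mu(z)>\lambda$, then $\mu(Q_r^\lambda(z))>\lambda r^n$ for some $r$. Apply Lemma \ref{AC} with $\tau=\max\{4,C_3^\nu\}\lambda^{-\nu}r^2$ at the point $(x,t+3\tau/4)$. It shows that $u>c\lambda$ on a fixed fraction of $Q_{Cr}^\lambda(z)$. Hence $|\{\MM\mu>\lambda\}|\le C|\{u>c\lambda\}|$, which gives the first inequality.

For the second, let $E=\{u>\lambda\}\cap\{\MM\mu\le\delta\lambda\}$, where $2\delta\le\eps_1$. Let $z=(x,t)\in E$, and take $z$ as the origin in the definition of smallness. Since $\mu(Q_r^{\lambda'}(z))\le\lambda'r^n$ for all $r$ and all $\lambda'>\delta\lambda$, the measure $\mu$ is $(2\delta,\lambda)$-small on every interval before $t$. Let $\tau(z)$ be the supremum of those $\tau$ for which $u$ is not $(\eps_2,\lambda)$-small at $t-\tau$. It is positive by \eqref{value}. It is at most $C_u\lambda^{-\nu-2/n}$, where $C_u$ depends also on the mass of $u$. By Lemma \ref{stage} and \eqref{value},
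\begin{equation}\label{large}
\iint_{0<t-s\le2\tau(z)}\Gamma(x-y,(K_1\lambda)^\nu(t-s))\,d\mu(y,s)>\eps_2\lambda .
\end{equation}
Integrating in $z$, we obtain the preliminary bound $|E|\le C_u\lambda^{-m-2/n}$.

Smallness fails at some time $t-\tau$ with $\tau\in(\tau(z)/2,\tau(z)]$. Apply Lemma \ref{AC} to the interval of length $\tau'=(C_3/\eps_2)^\nu\tau$ starting at that time. It shows that $u>c\lambda$ on a fixed fraction of $Q(z)=Q_{r(z)}^\lambda(z)$, where $r(z)=C(\lambda^\nu\tau(z))^{1/2}$.

Choose disjoint cylinders $Q_i=Q(z_i)$, with radii $r_i$, so that every $z\in E$ lies in some $Q_{5r_i}^\lambda(z_i)$ with $r(z)\le2r_i$. Let $E_i$ be the set of points assigned to $Q_i$. On $E_i$, \eqref{large} remains true with $2\tau(z)$ replaced by $8\tau(z_i)$. Chebyshev's inequality in $Q_{5r_i}^\lambda(z_i)$ and Fubini's theorem give
\[
\eps_2\lambda|E_i|\le C\lambda^{-\nu}r_i^2\sum_{h\ge0}e^{-c4^h}\mu(Q^\lambda_{C2^hr_i}(z_i))\le C\delta\lambda|Q_i| .
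\]
Summing over $i$, we arrive at
\[
|\{u>\lambda\}|\le C\delta\,|\{u>c\lambda\}|+|\{\MM\mu>\delta\lambda\}| ,
\]
with $c<1$ and $C$ independent of $\delta$.

Assume that $\MM\mu\in L^q$. By the preliminary bound, $\int_0^N\lambda^{q-1}|\{u>\lambda\}|\,d\lambda$ is finite for every $N$. Multiply the last inequality by $\lambda^{q-1}$, integrate over $(0,N)$, choose $\delta$ with $C\delta c^{-q}\le\frac12$, and let $N\to\infty$.
\end{proof}

\section{Zero sets and infinity sets}

By \eqref{pot}, the potential vanishes exactly when $k_j(\lambda)<\lambda^a$ for all $j$ and all $\lambda>0$. Thus \eqref{P3} locates the free boundary in terms of the measure.

\begin{corollary}
Let $u$ be as in Corollary \ref{global}, let $T=t_0$, and put
\[
\mathcal A=\sup_{j\ge0,\ \rho>0}\frac{\mu(B(x_0,\rho)\times I_j)}{\Theta(\rho,\tau_j)} .
\]
If $\mathcal A\le c$, then $u(z_0)=0$. If $\mathcal A\ge C$, then $u(z_0)>0$.
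\end{corollary}

Similarly, the set $\{u=\infty\}$ lies between the infinity sets of the potentials of $\mu/C$ and $C\mu$. In the elliptic theory this set is determined by the Riesz measure near each point \cite{KM}. Here it is not.

\begin{theorem}\label{inf}
There are two positive $m$-supercaloric functions of class $\BB$ in a neighbourhood of the origin which have the same Riesz measure, and of which one is finite and the other infinite at the origin.
\end{theorem}

\begin{proof}
Choose points $x_j$ with $|x_j|^2=2^{2-j}\log j$. For $M>0$ and $j_0\ge2$ let
\[
\mu_M=M\delta_{(0,-1)}+\sum_{j\ge j_0}2^{-jn/2}\delta_{(x_j,-2^{-j})}.
\]
For finitely many of these atoms, solve $u_t-\Delta u^m=0$ between the atoms, adding each one to the initial data at its time; see \cite{V}. The solutions increase with the number of atoms, and their masses stay below $\|\mu_M\|$. Their limit $u_M$ is $m$-supercaloric. By \eqref{cover}, applied to its truncations, $u_M\in\BB_I$. By monotone convergence its Riesz measure is $\mu_M$. Moreover, $u_M$ is positive near the origin, since it majorizes a Barenblatt solution.

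At the origin, with $T=1$, we have
\[
k_0(\lambda)=(4\pi)^{-n/2}M,\qquad k_j(\lambda)=(4\pi)^{-n/2}j^{-\lambda^{-\nu}}\quad\text{for }j\ge j_0 ,
\]
and the other $k_j$ vanish. Let $C$ be the constant of Corollary \ref{global}.

If $M$ is large, the levels of $\mu_M/C$ satisfy $\lambda_1\ge1$. Then $\lambda_{j+1}^a-\lambda_j^a\ge c/j$ for $j\ge j_0$, and so $u_M(0,0)=\infty$.

Next let $\lambda_*=2^{-1/\nu}$. Choose $j_0$ so large and $M$ so small that
\[
C\sum_{j\ge0}k_j(\lambda_*)\le\tfrac12\lambda_*^a,\qquad Ck_j(\lambda)<\tfrac12\lambda^a\quad\text{for all }j\text{ and all }\lambda>\lambda_* .
\]
This is possible because $k_j(\lambda_*)\le j^{-2}$ and $\sup_{\lambda\ge\lambda_*}\lambda^{-a}k_j(\lambda)\to0$ as $j\to\infty$. If the levels of $C\mu_M$ are at most $\lambda_*$ up to the index $j$, then $\lambda_j^a\le\frac12\lambda_*^a$ by \eqref{P1}, and hence $\lambda_{j+1}\le\lambda_*$. Therefore $u_M(0,0)\le\lambda_*$.

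Use the same $j_0$ for both values of $M$. The two Riesz measures then coincide for $t>-1$.
\end{proof}

Suppose that a quantity $W$, depending only on the Riesz measure in a small cylinder about $z_0$, always satisfied $cW\le u(z_0)\le CW+e$ with a finite error term $e$. The first function in Theorem \ref{inf} would make $W$ finite and the second would make it infinite. Thus a two-sided estimate must depend on the level that the solution has already reached, as \eqref{pot} does.

\begin{thebibliography}{99}

\bibitem{A} D.~G. Aronson, \emph{Bounds for the fundamental solution of a parabolic equation}, Bull. Amer. Math. Soc. 73 (1967), 890--896.

\bibitem{AC} D.~G. Aronson and L.~A. Caffarelli, \emph{The initial trace of a solution of the porous medium equation}, Trans. Amer. Math. Soc. 280 (1983), 351--366.

\bibitem{AP} B.~Avelin and M.~Parviainen, \emph{Wiener's criterion and resolutivity for the $p$-parabolic equation}, arXiv:2610.26466.

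\bibitem{BCP} Ph.~B\'enilan, M.~G. Crandall and M.~Pierre, \emph{Solutions of the porous medium equation in $\R^N$ under optimal conditions on initial values}, Indiana Univ. Math. J. 33 (1984), 51--87.

\bibitem{BG} L.~Boccardo and T.~Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989), 149--169.

\bibitem{BDG} V.~B\"ogelein, F.~Duzaar and U.~Gianazza, \emph{Porous medium type equations with measure data and potential estimates}, SIAM J. Math. Anal. 45 (2013), 3283--3330.

\bibitem{DGV} E.~DiBenedetto, U.~Gianazza and V.~Vespri, \emph{Harnack's inequality for degenerate and singular parabolic equations}, Springer, 2012.

\bibitem{G} E.~Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{KM} T.~Kilpel\"ainen and J.~Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. 172 (1994), 137--161.

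\bibitem{KLLP} J.~Kinnunen, P.~Lehtel\"a, P.~Lindqvist and M.~Parviainen, \emph{Supercaloric functions for the porous medium equation}, arXiv:1801.04121.

\bibitem{KL} J.~Kinnunen and P.~Lindqvist, \emph{Definition and properties of supersolutions to the porous medium equation}, J. Reine Angew. Math. 618 (2008), 135--168; erratum, 725 (2017), 249.

\bibitem{LS} V.~Liskevich and I.~I. Skrypnik, \emph{Pointwise estimates for solutions to the porous medium equation with measure as a forcing term}, Israel J. Math. 194 (2013), 259--275.

\bibitem{LSS} V.~Liskevich, I.~I. Skrypnik and Z.~Sobol, \emph{Estimates of solutions for the parabolic $p$-Laplacian equation with measure via parabolic nonlinear potentials}, arXiv:1205.1445.

\bibitem{M} J.~Moser, \emph{A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. 17 (1964), 101--134.

\bibitem{MW} B.~Muckenhoupt and R.~L. Wheeden, \emph{Weighted norm inequalities for fractional integrals}, Trans. Amer. Math. Soc. 192 (1974), 261--274.

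\bibitem{N} Q.-H. Nguyen, \emph{Potential estimates and quasilinear parabolic equations with measure data}, arXiv:1405.2587.

\bibitem{T} N.~S. Trudinger, \emph{Pointwise estimates and quasilinear parabolic equations}, Comm. Pure Appl. Math. 21 (1968), 205--226.

\bibitem{V} J.~L. V\'azquez, \emph{The porous medium equation. Mathematical theory}, Oxford University Press, 2007.

\end{thebibliography}

\end{document}
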